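\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]
  {\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cl}{cl}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
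\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Infinite class field towers with prescribed initial layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pro-$p$-group which virtually satisfies the
Golod--Shafarevich condition agrees, to any prescribed depth, with the Galois
group of an infinite Hilbert $p$-class field tower. It follows that a finite
abelian $p$-group is the $p$-class group of a number field with infinite
$p$-class field tower if and only if it is neither cyclic nor the Klein
four-group. We also obtain, for every $n$, infinite towers whose Galois groups
satisfy the unramified Fontaine--Mazur conjecture in all dimensions up to $n$.
Lastly, we show that every finite $p$-group is a direct factor of the Galois
group of an infinite tower.
\end{abstract}

\maketitle
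\tableofcontents

\section{Introduction}
This paper asks how an infinite Hilbert $p$-class field tower can begin. We show
that every beginning which the Golod--Shafarevich condition allows in group
theory occurs for a number field. We use this to list all $p$-class groups of
fields with an infinite tower, and to produce infinite towers which satisfy the
unramified Fontaine--Mazur conjecture up to any given dimension. The same
construction shows that the Galois group of an infinite tower can have torsion.

\subsection{Class field towers}
Fix a prime $p$. For a number field $K$, let $G_K$ be the Galois group of the
maximal unramified pro-$p$-extension of $K$, which is the union of the Hilbert
$p$-class field tower. We call $G_K$ the \emph{tower group}. Its abelianization
is the $p$-class group of $K$.

Golod and Shafarevich \cite{GS} proved that $G_K$ is infinite once the rank of
the $p$-class group is large compared with the degree of $K$. In the opposite
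direction, two kinds of $p$-class groups are known to force a finite tower over
every number field: the cyclic groups and, by a theorem of Furtw\"angler and
Taussky \cite{Taussky}, the group $(\ZZ/2\ZZ)^2$. Taussky asked whether the
abelianization of a $p$-group always bounds its derived length. Work of It\^o
\cite{Ito}, Hobby \cite{Hobby} and Serre \cite{Serre} shows that this happens in
no further case. These authors construct abstract groups, so their results leave
open whether some other class group forces finiteness for arithmetic reasons.

The critical case is that of $p$-rank two, and it has mostly been studied for
imaginary quadratic fields. For $p=2$ there is an infinite example due to
Schmithals \cite{Schmithals}. For odd $p$, rank at least three gives an infinite
tower by Koch--Venkov \cite{KV}, and McLeman \cite{McLeman} gave a sufficient
condition in rank two in terms of Massey products. Ahlqvist and Carlson
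\cite{AC} found formulas for these products, and a computer search then gave
them the first infinite examples, for $p=3$ and $p=5$. In their examples with
$p=3$, both invariants of the $3$-class group are divisible by $9$. On the
finite side, Luo \cite{Luo}, building on Pink \cite{Pink}, has proved for $p>3$
that the tower is finite if the relations have Zassenhaus type $(3,3)$.

\subsection{Prescribing the tower group}
Ozaki \cite{Ozaki} proved that every \emph{finite} $p$-group $Q$ is the tower
group of some number field. Hajir, Maire and Ramakrishna \cite{HMR} simplified
the proof and bounded the degree of the field by $O(|Q|)$, or by $O(|Q|^2)$ in
the presence of $p$th roots of unity. For odd $p$, Kim \cite{Kim} recently
lowered the bound to $O(p^{f}\log^2|Q|)$, where $f$ is the length of the
Frattini series of $Q$.

These constructions give finite towers. They reach infinite groups only over
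fields of infinite degree. Over a number field, the difficulty is that each
enlargement of the field brings new units, and each new unit may impose a new
relation on the tower group at a depth which the construction no longer
controls.

\subsection{Overview of main results}
\subsubsection*{The class field tower problem}
Write $P_n(G)$ for the lower $p$-central series of a pro-$p$-group $G$. We call
a finitely generated pro-$p$-group \emph{virtually Golod--Shafarevich} if some
open subgroup maps onto a group satisfying the Golod--Shafarevich condition,
where the generators may carry arbitrary weights (Definition \ref{def:gs}). Such
a group is infinite. Our main result is an analogue of Ozaki's theorem for
infinite towers.

\begin{introthm}{\ref{thm:main}}
Let $\Gamma$ be a virtually Golod--Shafarevich pro-$p$-group and let $n\geq 2$.
There are infinitely many number fields $K$ such that
\[
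  G_K/P_n(G_K)\cong \Gamma/P_n(\Gamma)
\]
and $G_K$ is virtually Golod--Shafarevich. In particular, these fields have
infinite $p$-class field towers.
\end{introthm}

Some hypothesis is needed, as the example $\Gamma=\ZZ_p$ shows. Boston
\cite{Boston} has conjectured that the infinitude of a tower is always detected
by the Golod--Shafarevich inequality for an open subgroup. If every infinite
tower group is virtually Golod--Shafarevich in our sense, then the theorem
describes all quotients $G_K/P_n(G_K)$ of infinite tower groups. For the class
group we obtain a complete answer without any conjecture.

\begin{introthm}{\ref{thm:class}}
A finite abelian $p$-group is the $p$-class group of a number field with
infinite $p$-class field tower if and only if it is neither cyclic nor
isomorphic to $(\ZZ/2\ZZ)^2$. Each such group occurs for infinitely many fields.
\end{introthm}

Thus the two classical finiteness criteria are the only ones. In particular,
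infinite towers of $p$-rank two exist for every $p$, and they exist with
$p$-class group $(\ZZ/p\ZZ)^2$ for odd $p$ and with $2$-class group
$\ZZ/2\ZZ\times\ZZ/4\ZZ$.

The unramified Fontaine--Mazur conjecture \cite[Conjecture 5a]{FM} predicts that
all $p$-adic representations of $G_K$ have finite image. The Golod--Shafarevich
condition prevents $G_K$ from being $p$-adic analytic, but it does not exclude
analytic quotients. Luo \cite{Luo} proved the prediction in dimension two when
$p$ is odd and $K$ is imaginary quadratic of $p$-rank two, which covers the
infinite towers of \cite{AC}. We find infinite towers for which it holds up to
any given dimension.

\begin{introthm}{\ref{thm:fm}}
For every $n\geq1$ there are infinitely many number fields $K$ such that $G_K$
is infinite and every continuous homomorphism $G_K\to\GL_n(\overline{\QQ}_p)$
has finite image.
\end{introthm}

The fields in these theorems have large degree, and in the last one they depend
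on $n$. We do not settle the remaining cases of the tower problem for imaginary
quadratic fields.

\subsubsection*{Extensions of tower groups}
The arithmetic input is Proposition \ref{prop:step}. It extends a tower group,
finite or infinite, by a finite module, at the cost of a field extension of
degree at most $p^2$. The number of units that it requires is linear in the
number of relations involved, and it does not depend on the size of the module.

To prove Theorem \ref{thm:main}, we first realize a deep finite quotient
$\Gamma/N$ as the tower group of a field whose degree is not much larger than
$\log[\Gamma:N]$. One more application of the proposition gives a tower group
which maps onto $\Gamma/N^p[N,N]$. The uncontrolled relations then lie twice as
deep as $N$, and there are too few of them to destroy the Golod--Shafarevich
condition.

Applied to an infinite tower, the proposition gives exact realizations.

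\begin{introthm}{\ref{thm:torsion}}
There is an infinite pro-$p$-group $G_0$ such that every pro-$p$-group $G$ having
a finite normal subgroup $H$ with $G/H\cong G_0$ is the tower group of a number
field. In particular, every finite $p$-group is a direct factor of an infinite
tower group.
\end{introthm}

Hence infinite tower groups can have torsion, and so infinite cohomological
dimension. This contrasts with the many tower groups which Vogel \cite{Vogel}
has shown to be mild, and therefore of cohomological dimension two.

\subsection*{Roadmap}
Section \ref{sec:groups} collects what we need about Golod--Shafarevich groups.
Section \ref{sec:etale} describes, in terms of \'etale cohomology, the effect of
allowing ramification at new primes. Section \ref{sec:extension} contains the
main construction. From Ozaki \cite{Ozaki} and Hajir--Maire--Ramakrishna
\cite{HMR} we take the use of Minkowski units, the absorption of ramification by
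a cyclic base change, and a preliminary base change to deal with roots of unity.
Section \ref{sec:towers} proves Theorems \ref{thm:main}, \ref{thm:class} and
\ref{thm:fm}. Appendix \ref{app} derives a statement on weights from the work of
Ershov \cite{Ershov}.

\section{Golod--Shafarevich groups}\label{sec:groups}
All subgroups of pro-$p$-groups are closed and all homomorphisms are continuous.
For a pro-$p$-group $G$ we put $\Phi(G)=G^p[G,G]$, $P_1(G)=G$ and
$P_{n+1}(G)=P_n(G)^p[P_n(G),G]$. The lower central series is $\gamma_n(G)$ and
the Zassenhaus filtration is $D_n(G)$. We write $d(G)$ and $r(G)$ for the
dimensions of $H^1(G,\FF_p)$ and $H^2(G,\FF_p)$. By Nakayama's lemma, if
$S\subseteq R$ are normal in $G$ and $R=S\,R^p[R,G]$, then $S=R$.

Let $F(\cX)$ be the free pro-$p$-group on a finite set $\cX$, and give each
$x\in\cX$ a \emph{weight} $W(x)\in(0,1)$. Embed $F(\cX)$ in the ring of
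non-commutative power series over $\FF_p$ by $x\mapsto 1+u_x$. The weight of a
monomial is the product of the weights of its letters. For $f\neq1$, let $W(f)$
be the largest weight of a monomial occurring in $f-1$, and put $W(1)=0$. For a
countable set $\cR\subseteq F(\cX)$, put $W(\cR)=\sum_{f\in\cR}W(f)$.

\begin{definition}\label{def:gs}
A pro-$p$-group is \emph{Golod--Shafarevich} if it has a presentation
$\langle\cX\mid\cR\rangle$ and weights such that $W(\cX)-W(\cR)>1$. A finitely
generated pro-$p$-group is \emph{virtually Golod--Shafarevich} if some open
subgroup has a Golod--Shafarevich quotient.
\end{definition}

The first class is called generalized Golod--Shafarevich in \cite{Ershov}. Its
members are infinite \cite[Corollary 2.2 and Lemma 2.4]{Ershov}. If there are
$d$ generators, all of weight $t$, the condition is the familiar inequality
$1-dt+\sum_k r_kt^k<0$, where $r_k$ counts the relations of depth $k$.

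For $V=\langle\cX\mid\cR\rangle$ and $0<\eps<1$, let $V_\eps$ be the image in
$V$ of $\{f: W(f)\leq\eps\}$. This is an open normal subgroup. We have
$W([f,g])\leq W(f)W(g)$ and $W(f^p)=W(f)^p$. Therefore, with
$\kappa=\max_xW(x)$,
\begin{equation}\label{eq:filtration}
  \Phi(V_\eps)\subseteq V_{\eps^2}\,,\qquad D_k(V)\subseteq V_{\kappa^k}\,.
\end{equation}

\begin{lemma}\label{lem:light}
Let $\Gamma$ be virtually Golod--Shafarevich. Then some open subgroup of
$\Gamma$ maps onto a group $V=\langle\cX\mid\cR\rangle$ with weights satisfying
\[
  W(\cX)-W(\cR)>1\qquad\text{and}\qquad
  \log_p[V:V_\eps]=O(\eps^{-3/2})\quad(\eps\to0)\,.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:contraction} we can arrange the first inequality
together with $\sum_xW(x)^{3/2}<1$. The number $\log_p[V:V_\eps]$ is at most the
number of monomials of weight greater than $\eps$, which is at most
\[
  \eps^{-3/2}\sum_{k\geq0}\Big(\sum_xW(x)^{3/2}\Big)^k\,.\qedhere
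\]
\end{proof}

\begin{lemma}\label{lem:freeproduct}
Let $A=\prod_{i=1}^k\ZZ/q_i\ZZ$, with all $q_i>1$, be a finite abelian $p$-group
which is neither cyclic nor $(\ZZ/2\ZZ)^2$. Then the pro-$p$-group
$\Gamma=\langle x_1,\dots,x_k\mid x_1^{q_1},\dots,x_k^{q_k}\rangle$ is virtually
Golod--Shafarevich and has abelianization $A$.
\end{lemma}

\begin{proof}
The abelianization is clear. By Reidemeister--Schreier, the kernel of
$\Gamma\to A$ has a presentation with $1+|A|(k-1)$ generators and
$\sum_i|A|/q_i$ relations. The assumption on $A$ says that $\sum_i(1-1/q_i)>1$,
so there are at least two more generators than relations. If every generator is
given weight $2/3$, then $W(\cX)-W(\cR)\geq4/3$.
\end{proof}

\section{Ramified primes and \'etale cohomology}\label{sec:etale}
In this section $K$ is a totally imaginary number field, $X=\Spec\OO_K$ and
$G=G_K$. The unit rank of $K$ is $u(K)=[K:\QQ]/2-1$. By a \emph{module} we mean
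a finite $\FF_p$-vector space with a continuous action of $G$. We regard it also
as a locally constant \'etale sheaf on $X$.

\subsection{Background on duality}
Artin--Verdier duality \cite{Mazur}, \cite[II.3]{Milne} states that the pairing
\[
  H^i(X,A)\times\Ext_X^{3-i}(A,\GG_m)\to H^3(X,\GG_m)=\QQ/\ZZ
\]
is perfect for every module $A$. It is compatible with local duality at the
closed points of $X$. Put $\delta=1$ if $\mu_p\subset K$ and $\delta=0$
otherwise. We use the following standard facts.
\begin{itemize}
\item[(D1)] $H^2(X,\FF_p)$ is dual to
  $\Sel(K)=\{a\in K^\times: p\mid v(a)\text{ for all }v\}/K^{\times p}$, and
  therefore has dimension $d(G)+u(K)+\delta$.
\item[(D2)] $H^3(X,A)$ is dual to the group of Galois equivariant homomorphisms
  $A\to\mu_p(\overline K)$. It vanishes if $\delta=0$.
\item[(D3)] For a finite extension $K'/K$, the pullback on
  $H^3(-,\GG_m)=\QQ/\ZZ$ is multiplication by $[K':K]$.
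\end{itemize}

Let $\widetilde X\to X$ be the pro-\'etale cover with group $G$. Its cohomology
is the colimit over the finite layers, and $H^1(\widetilde X,\FF_p)=0$. Let
$\Pi$ be the Pontryagin dual of $H^2(\widetilde X,\FF_p)$, a compact
$\FF_p[[G]]$-module. Then $H^2(\widetilde X,A)=\Hom(\Pi,A)$ for every module
$A$, and the Hochschild--Serre spectral sequence gives an exact sequence,
natural in $A$,
\begin{equation}\label{eq:hs}
  0\to H^2(G,A)\to H^2(X,A)\xrightarrow{\ \xi\mapsto\xi^\flat\ }\Hom_G(\Pi,A)\,.
\end{equation}
Together with (D1), this recovers Shafarevich's bound
\begin{equation}\label{eq:shaf}
  r(G)\leq d(G)+u(K)+1\,.
\end{equation}

For a finite set $T$ of primes not dividing $p$, let $\cG_T$ be the maximal
pro-$p$-quotient of $\pi_1(X\setminus T)$ and let $\cN_T=\ker(\cG_T\to G)$. The
same spectral sequence shows that $H^i(\cG_T,A)\to H^i(X\setminus T,A)$ is
bijective for $i=1$ and injective for $i=2$.

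\subsection{The class of a prime}
Fix an open normal subgroup $U$ of $G$, with fixed field $L$, and put
$\Lambda=\FF_p[G/U]$. A \emph{marked prime} is a prime $v\nmid p$ of $K$ which
splits completely in $L(\mu_p)$, together with a prolongation of $v$ to
$\overline K$ and an element $\tau_v$ of the inertia group which generates its
maximal pro-$p$-quotient.

Let $A$ be a finite $\Lambda$-module and let $T$ be a finite set of distinct
marked primes. For $v\in T$, evaluation at $\tau_v$ identifies
$H^2_v(X,A)=H^1(K_v,A)/H^1_{\mathrm{ur}}(K_v,A)$ with $A$. The localization
sequence thus takes the form
\begin{equation}\label{eq:loc}
  H^1(\cG_T,A)\xrightarrow{\ c\mapsto(c(\tau_v))\ }\bigoplus_{v\in T}A
  \xrightarrow{\ \sum\cl_v\ }H^2(X,A)\to H^2(X\setminus T,A)\,.
\end{equation}
The maps $\cl_v$ are natural in $A$ and do not depend on $T$. Put
\[
  [v]=\cl_v(1)\in H^2(X,\Lambda)\,,\qquad [T]=([v])_{v\in T}\in H^2(X,\Lambda^T)\,.
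\]
We identify $a\in A$ with the homomorphism $\Lambda\to A$ sending $1$ to $a$, so
that $\cl_v(a)=a_*[v]$.

The first lemma is the usual governing field argument; compare \cite{GM}.

\begin{lemma}\label{lem:cheb}
Every class in $H^2(X,\Lambda)$ equals $[v]$ for infinitely many marked primes
$v$. If $K_1/K$ is cyclic of degree $p$ and ramified at some prime not dividing
$p$, then $v$ may in addition be taken inert in $K_1$.
\end{lemma}

\begin{proof}
By Shapiro's lemma and (D1), the group $H^2(X,\Lambda)=H^2(\Spec\OO_L,\FF_p)$ is
dual to $\Sel(L)$. The class $[v]$ is the image of a generator of the cohomology
with supports in the marked prime $w$ of $L$ above $v$. By local duality, it is
a non-zero multiple of the $p$th power residue symbol at $w$. Replacing $\tau_v$
by a power, we can scale $[v]$ by any element of $\FF_p^\times$.

The field $L'=L(\mu_p,\sqrt[p]{\Sel(L)})$ is Galois over $K$. Since
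$[L(\mu_p):L]$ is prime to $p$, Kummer theory gives
$\Gal(L'/L(\mu_p))=\Hom(\Sel(L),\mu_p)$, and the residue symbol at $w$ is the
Frobenius element. The first claim now follows from Chebotarev's theorem. So
does the second, because $L'/K$ is unramified away from $p$ and hence linearly
disjoint from $K_1$.
\end{proof}

The group $\cN_T$ is generated by the conjugates of the $\tau_v$. The next lemma
determines the linear relations between them. Let $(e_v)$ be the standard basis
of $\Lambda^T$.

\begin{lemma}\label{lem:kernel}
Let $b\colon\Lambda^T\to B$ be a homomorphism of finite $\Lambda$-modules. There
is a $\cG_T$-equivariant homomorphism $\cN_T\to B$ sending each $\tau_v$ to
$b(e_v)$ if and only if $b\circ[T]^\flat=0$.
\end{lemma}

\begin{proof}
Let $\widetilde T$ be the preimage of $T$ in $\widetilde X$. The localization
sequence for $\widetilde X$ is the $G$-equivariant exact sequence
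\[
  0\to\Hom(\cN_T,B)\to H^2_{\widetilde T}(\widetilde X,B)\to\Hom(\Pi,B)\,.
\]
Let $\beta$ be the pullback to the middle term of $(b(e_v))_v\in H^2_T(X,B)$.
Since $G$ permutes the primes above each $v$ transitively, $\beta$ is the only
invariant element which takes the value $b(e_v)$ on each $\tau_v$. The required
homomorphism therefore exists if and only if $\beta$ maps to zero. The image of
$\beta$ is $(b_*[T])^\flat=b\circ[T]^\flat$.
\end{proof}

\subsection{Two lifting lemmas}
If $G$ is finite and $U=1$, then $\Pi=\OO_L^\times\otimes\FF_p$, and the
following lemma is a lower bound for the number of Minkowski units, as in
\cite{Ozaki,HMR}. We need it for infinite $G$ as well.

\begin{lemma}\label{lem:mink}
If $0\leq m\leq u(K)-r(G)$, then there is a class $\eta\in H^2(X,\Lambda^m)$
such that $\eta^\flat\colon\Pi\to\Lambda^m$ is surjective.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\Lambda$. The cokernel of
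$H^2(X,\Lambda)\to H^2(X,\FF_p)$ embeds in $H^3(X,I)$, which by (D2) has
dimension $\delta\dim I/I^2\leq d(G)$. By (D1), the image has dimension at least
$u(K)$. We may thus choose $\eta_1,\dots,\eta_m\in H^2(X,\Lambda)$ whose images
are linearly independent modulo $H^2(G,\FF_p)$. By \eqref{eq:hs}, the composite
$\Pi\to\Lambda^m\to\FF_p^m$ is surjective. As $\Lambda$ is local, so is
$\eta^\flat$.
\end{proof}

\begin{lemma}\label{lem:lift}
Suppose that $K$ has degree $p$ over a totally imaginary field $K_0$ and that
$G_K\to G_{K_0}$ is an isomorphism. Then, for every surjection of modules
$\pi\colon A\to B$, we have $H^2(G,B)\subseteq\pi_*H^2(X,A)$.
\end{lemma}

\begin{proof}
Let $J=\ker\pi$ and $X_0=\Spec\OO_{K_0}$. A class in $H^2(G,B)$ is pulled back
from $X_0$, and hence so is its image $\zeta\in H^3(X,J)$. We must show that
$\zeta=0$. By (D2) we may assume that $\mu_p\subset K$, and then
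$\mu_p\subset K_0$. Every equivariant homomorphism $f\colon J\to\mu_p$ is then
defined over $X_0$. Thus $f_*\zeta$ is the pullback of an element of
$H^3(X_0,\GG_m)$ which is killed by $p$, and it vanishes by (D3). Now apply (D2).
\end{proof}

\section{Extensions of tower groups}\label{sec:extension}

\subsection{The main construction}

\begin{proposition}\label{prop:step}
Let $K$ be totally imaginary and $G=G_K$. Let $1\to M\to G'\to G\to1$ be an
extension of pro-$p$-groups with $M$ finite elementary abelian, and assume that
\begin{itemize}
\item[(a)] $M\subseteq\Phi(G')$, or
\item[(b)] $G'=G\times M$ and $|M|=p$.
\end{itemize}
Write $G'=F/R'$ with $F$ free of rank $d=d(G')$, and let $R\subseteq F$ be the
preimage of $M$. Suppose that $R'$ is generated by $\Phi(R)$ and the conjugates
of $t$ elements $\rho_1,\dots,\rho_t$, and that
\begin{equation}\label{eq:units}
  u(K)\geq 2r(G)+t+d+1\,.
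\end{equation}
Then there is an extension $K'/K$ of degree $p$ or $p^2$ such that
\[
  G_{K'}\cong F/R''\qquad\text{with}\qquad R''[R,R]=R'\,.
\]
If $M=0$, one can take $[K':K]=p$, with $G_{K'}\to G_K$ an isomorphism.
\end{proposition}

The plan is to realize $G'\times\ZZ/p\ZZ$ by a ramified extension of $K$ in which
every inertia group injects into the second factor, and to let $K'$ be the field
cut out by that factor. The ramified primes have to be chosen so that they create
nothing more.

\begin{proof}
Put $\widetilde M=M\oplus\FF_p$ and $\widetilde G=G'\times\FF_p$. Let
$\omega\in H^2(G,\widetilde M)$ be the class of the extension $\widetilde G$.
Let $U_0$ be the kernel of the action of $G$ on $M$. We use the notation of
Section \ref{sec:etale} with $U=\Phi(U_0)$.

The module $M$ has generators $m_1,\dots,m_s$ with $s\leq r(G)+1$. Indeed, in
case (a) the presentation $F/R$ of $G$ is minimal, and in case (b) we take $s=1$.
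Let $e_0,\dots,e_s$ be the basis of $\Lambda^{s+1}$ and define a surjection
\[
  \pi\colon\Lambda^{s+1}\to\widetilde M\,,\qquad
  \pi(e_0)=(0,1)\,,\quad\pi(e_i)=(m_i,1)\quad(1\leq i\leq s)\,.
\]
Let $J$ be its kernel. We will construct $K'$ of degree $p$ under the assumption
\begin{equation}\label{eq:star}
  \omega\in\pi_*H^2(X,\Lambda^{s+1})\,.
\end{equation}
This suffices. The assumption holds if $M=0$, since then $\omega=0$. For $M=0$
we have $s=0$ and may take $t=r(G)$, and the argument below uses only
$u(K)\geq r(G)+s+t+d=2r(G)+d(G)$. So in general \eqref{eq:units} allows us first
to replace $K$ by an extension of degree $p$ with the same tower group, after
which \eqref{eq:star} holds by Lemma \ref{lem:lift}.

For a set $T=\{v_0,\dots,v_s\}$ of marked primes we write $\tau_i=\tau_{v_i}$.

\medskip\noindent\emph{Step 1: solutions with prescribed inertia.}
We find a finite set $T_0$ of primes and a class $\xi\in H^2(X,\Lambda^{s+1})$
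with $\xi^\flat(\Pi)\subseteq J$ such that the following holds.
\begin{itemize}
\item[($*$)] If $T=\{v_0,\dots,v_s\}$ is disjoint from $T_0$ and
  $\pi_*[T]=\pi_*\xi$, then there is a surjection
  $\psi\colon\cG_T\to\widetilde G$ over $G$ with $\psi(\tau_i)=\pi(e_i)$ for
  all $i$.
\end{itemize}

By \eqref{eq:star} and Lemma \ref{lem:cheb}, there is a set $T_0$ of marked
primes with $\pi_*[T_0]=\omega$. By \eqref{eq:loc}, the class $\omega$ dies in
$H^2(X\setminus T_0,\widetilde M)$, and hence in $H^2(\cG_{T_0},\widetilde M)$.
So there is a homomorphism $\psi_0\colon\cG_{T_0}\to\widetilde G$ over $G$. If
$\omega=0$ we take $T_0$ to be empty instead. For $v\in T_0$, put
$a_v=\psi_0(\tau_v)\in\widetilde M$, choose a lift $\tilde a_v\in\Lambda^{s+1}$,
and define
\[
  \xi=\sum_{v\in T_0}(\tilde a_v)_*[v]\,,\qquad\text{so that}\qquad
  \pi_*\xi=\sum_{v\in T_0}\cl_v(a_v)\,.
\]
Lemma \ref{lem:kernel}, applied to the restriction of $\psi_0$ to $\cN_{T_0}$,
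gives $\pi\circ\xi^\flat=0$.

Let $T$ be as in ($*$). Then $\sum_i\cl_{v_i}(\pi(e_i))=\sum_{v\in T_0}\cl_v(a_v)$.
By \eqref{eq:loc}, there is a cocycle $c\colon\cG_{T\cup T_0}\to\widetilde M$
with $c(\tau_i)=\pi(e_i)$ for all $i$ and $c(\tau_v)=-a_v$ for $v\in T_0$. The
homomorphism $\psi=c\cdot\psi_0$ is unramified at $T_0$ and sends $\tau_i$ to
$\pi(e_i)$. It is surjective because the $\pi(e_i)$ generate the module
$\widetilde M$. This proves ($*$).

\medskip\noindent\emph{Step 2: adjusting the class.}
We find $\xi''\in H^2(X,\Lambda^{s+1})$ with
\begin{equation}\label{eq:xi}
  \pi_*\xi''=\pi_*\xi\qquad\text{and}\qquad(\xi'')^\flat(\Pi)=J\,.
\end{equation}
Put $m=s+t+d$. Then $m\leq u(K)-r(G)$, so Lemma \ref{lem:mink} provides
$\eta=(\eta_1,\dots,\eta_m)$ and elements $y_1,\dots,y_m\in\Pi$ which
$\eta^\flat$ sends to the standard basis of $\Lambda^m$. Adding to $\xi$ a class
$j_*\eta_k$ with $j\in J$ does not change $\pi_*\xi$. Put
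\[
  \xi'=\xi-\sum_k\big(\xi^\flat(y_k)\big)_*\eta_k\,,\qquad J'=(\xi')^\flat(\Pi)\subseteq J\,.
\]
Then $(\xi')^\flat(y_k)=0$ for all $k$. As $\Pi$ is generated by $\ker\eta^\flat$
and the $y_k$, it follows that $J'=(\xi')^\flat(\ker\eta^\flat)$.

We claim that $J/J'$ is generated by $m$ elements. If $j_1,\dots,j_m\in J$
represent such generators, then $\xi''=\xi'+\sum_k(j_k)_*\eta_k$ satisfies
\eqref{eq:xi}, since $(\xi'')^\flat$ agrees with $(\xi')^\flat$ on
$\ker\eta^\flat$ and sends $y_k$ to $j_k$.

To prove the claim, choose an auxiliary set $T'$, disjoint from $T_0$, with
$[T']=\xi'$. Put $B=\Lambda^{s+1}/J'$. Lemma \ref{lem:kernel} gives an
equivariant surjection $\cN_{T'}\to B$ with $\tau_i\mapsto e_i$. The quotient of
$\cG_{T'}$ by its kernel is an extension $\cE$ of $G$ by $B$. The surjection
provided by ($*$) factors through $\cE\to\widetilde G$, and the kernel of this
map is $J/J'$. Lift $F\to G'\subset\widetilde G$ to $\varphi\colon F\to\cE$.
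Since $\varphi(R)\subseteq B$, we have $\varphi(\Phi(R))=1$. Let $x_1,\dots,x_d$
be a basis of $F$, and let $\mu_i\in R$ map to $m_i$. The $m$ elements
\[
  \varphi(\rho_k)\ \ (1\leq k\leq t)\,,\qquad
  [\varphi(x_j),e_0]\ \ (1\leq j\leq d)\,,\qquad
  e_i\,e_0^{-1}\varphi(\mu_i)^{-1}\ \ (1\leq i\leq s)
\]
lie in $J/J'$. Let $B'$ be the submodule they generate. The group $\cE$ is
generated by $\varphi(F)$ and the $e_i$. Hence $\cE/B'$ is generated by the image
of $F/R'$ and the central element $e_0$. This gives a surjection
$\widetilde G\to\cE/B'$ whose composite with $\cE/B'\to\widetilde G$ is the
identity. Therefore $B'=J/J'$, as claimed.

\medskip\noindent\emph{Step 3: the choice of primes.}
By Lemma \ref{lem:cheb}, choose $T=\{v_0,\dots,v_s\}$ disjoint from $T_0$ with
$[T]=\xi''$. In case (b) we impose one more condition. There $\omega=0$, so
$\pi_*\xi''=0$, and the $M$-component of this equation says that
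$\cl_{v_1}(1)=0$ in $H^2(X,\FF_p)$. By \eqref{eq:loc}, there is a cyclic
extension $K_1/K$ of degree $p$ which is ramified exactly at $v_1$. We choose
$v_1$ first, and then take $v_0$ inert in $K_1$.

Let $\psi\colon\cG_T\to\widetilde G$ be given by ($*$). We claim that it induces
an isomorphism
\begin{equation}\label{eq:frattini}
  \cN_T/\Phi(\cN_T)\cong\widetilde M\,.
\end{equation}
If not, then by Nakayama's lemma the left side has a quotient module $B''$ which
is an extension of $\widetilde M$ by $\FF_p$. The group $U_0$ acts on $B''$
through a homomorphism to $\Hom(\widetilde M,\FF_p)$. So $U=\Phi(U_0)$ acts
trivially, and $B''$ is a $\Lambda$-module generated by the images of the
$\tau_i$. By Lemma \ref{lem:kernel} and \eqref{eq:xi}, it is a quotient of
$\Lambda^{s+1}/J=\widetilde M$. This is impossible, since $|B''|>|\widetilde M|$.

\medskip\noindent\emph{Step 4: the field $K'$.}
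Let $\chi\colon\cG_T\to\FF_p$ be the second component of $\psi$, and let $K'/K$
be the corresponding extension of degree $p$. Let $\cH$ be the quotient of
$\cG_T$ by the normal closure of the $\tau_i^p$, and let $H$ be the kernel of
$\chi$ on $\cH$. Then $H=G_{K'}$. Indeed, $\chi(\tau_i)=1$ for all $i$, so the
inertia groups in $\cH$ meet $H$ trivially. Conversely, the maximal unramified
pro-$p$-extension of $K'$ is a Galois pro-$p$-extension of $K$, unramified
outside $T$, whose inertia groups at $T$ have order $p$.

Let $\widetilde N$ be the image of $\cN_T$ in $\cH$, and put
\[
  C=[\widetilde N,\widetilde N]\,,\qquad N=\widetilde N\cap H\,,\qquad z=\tau_0\,.
\]
Since $\widetilde N$ is generated by elements of order $p$, we have
$C=\Phi(\widetilde N)$. By \eqref{eq:frattini}, we get $\cH/C=\widetilde G$,
$H/C=G'$ and $N/C=M$. Moreover, $\widetilde N=N\rtimes\langle z\rangle$, and $z$
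is central in $\cH$ modulo $C$.

\medskip\noindent\emph{Step 5: we have $C=[N,N]$.}
Suppose not. Then there is a normal subgroup $C_1$ of $\cH$ with
$[N,N]\subseteq C_1\subset C$ and with $C/C_1$ central of order $p$. The map
\[
  \lambda\colon\cH\to C/C_1\,,\qquad g\mapsto[g,z]\,,
\]
is a homomorphism. It vanishes on $\Phi(\cH)$ and on $z$. It suffices to show
that it vanishes on $N$, for then $\widetilde N/C_1$ is abelian, contradicting
$C_1\neq C$.

In case (a), this follows from $N\subseteq\Phi(\cH)$. In case (b), let
$\sigma\in\cH$ be a Frobenius lift in the marked decomposition group at $v_0$.
Since the norm of $v_0$ is $1$ modulo $p$, the element $\sigma$ commutes with
$z$, so $\lambda(\sigma)=1$. Consider the image of $\sigma$ in
\[
  \cH/\Phi(\cH)=G/\Phi(G)\times M\times\FF_p\,.
\]
Its first component is trivial, since $U=\Phi(G)$ and $v_0$ splits in $L$. The
projection to $M$ is a character ramified exactly at $v_1$, so it differs from a
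character defining $K_1$ by an unramified character. As $v_0$ is inert in $K_1$,
the second component of $\sigma$ is non-trivial. Hence $\sigma$ and $z$ span
$M\times\FF_p$, which contains the image of $N$. So $\lambda$ vanishes on $N$.

\medskip
Finally, lift $F\to G'=H/[N,N]$ to a homomorphism $F\to H$. It is surjective,
because $[N,N]\subseteq\Phi(H)$, and it maps $R$ onto $N$. Its kernel $R''$
therefore satisfies $R''[R,R]=R'$. If $M=0$, then $N=[N,N]$, so the kernel $N$
of $G_{K'}\to G_K$ is trivial.
\end{proof}

\begin{corollary}\label{cor:exact}
In Proposition \ref{prop:step}, we have $G_{K'}\cong G'$ if
$[R,R]\subseteq[R',F]$. This condition, and one of \textup{(a)} and
\textup{(b)}, holds whenever $|M|=p$.
\end{corollary}

\begin{proof}
The first statement is Nakayama's lemma. If $|M|=p$, then $R/R'$ is cyclic, so
$[R,R]=[R',R]$. Moreover $M$ is central, and if it is not contained in
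$\Phi(G')$, then some maximal subgroup of $G'$ is a complement to it.
\end{proof}

\subsection{Finite tower groups in small degree}
The next theorem is a quantitative form of Ozaki's theorem. It is close in spirit
to Kim's bound \cite{Kim}. For our application it is essential that
$\log|Q|$ enters linearly.

\begin{theorem}\label{thm:finite}
Let $Q\neq1$ be a finite $p$-group of order $p^\ell$, exponent $p^e$ and
nilpotency class $c$, and put $d=d(Q)$. Then $r(Q)\leq d(\ell+1)$, and for every
integer $b\geq5d(\ell+1)$ there is a totally imaginary field $K$ with
\[
  G_K\cong Q\,,\qquad u(K)\geq b\,,\qquad
  [K:\QQ]\leq 2b\,p^{1+2e(d+\lceil\log_2c\rceil)}\,.
\]
\end{theorem}

\begin{proof}
Write $Q=F/S$ with $F$ free on $x_1,\dots,x_d$. Let $R'\subset R$ be normal
subgroups of $F$ with $[R:R']=p$, and let $\rho_1,\dots,\rho_k$ be normal
generators of $R$. We may assume that $\rho_2,\dots,\rho_k\in R'$. These elements,
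together with $\rho_1^p$ and the $[\rho_1,x_j]$, are $k+d$ normal generators of
$R'$. By induction, every quotient of $Q$ has relation rank at most $d(\ell+1)$.
So \eqref{eq:units} holds in all the steps below as soon as $u(K)\geq b$.

The field $\QQ(\mu_5)$ has class number one and unit rank one. Applying
Proposition \ref{prop:step} repeatedly with $M=0$, we reach a field with trivial
tower group, unit rank at least $b$ and degree at most $2bp$. By Corollary
\ref{cor:exact}, we reach the tower group $Q/\gamma_2(Q)$ in at most $de$ further
steps of order $p$.

For $a\geq2$, we pass from $Q/\gamma_a(Q)$ to $Q/\gamma_{2a-1}(Q)$ in $e$ steps,
through the groups $F/R_j$ with
\[
  R_j=S\,\gamma_a(F)^{p^j}\gamma_{2a-1}(F)\qquad(0\leq j\leq e)\,.
\]
Each $R_j/R_{j+1}$ is elementary abelian and satisfies (a). Furthermore
\[
  [R_j,R_j]\subseteq[S,F]\,\gamma_{2a}(F)\subseteq[R_{j+1},F]\,,
\]
so Corollary \ref{cor:exact} applies. Doing this for $a=2^i+1$ with
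$0\leq i<\lceil\log_2c\rceil$, we arrive at $Q$. Each step multiplies the degree
by at most $p^2$.
\end{proof}

\subsection{Infinite tower groups with torsion}

\begin{theorem}\label{thm:torsion}
There is an infinite pro-$p$-group $G_0$ such that every pro-$p$-group $G$ having
a finite normal subgroup $H$ with $G/H\cong G_0$ is the tower group of a number
field. In particular, every finite $p$-group is a direct factor of an infinite
tower group.
\end{theorem}

\begin{proof}
Call a group \emph{stable} if it is the tower group of totally imaginary fields
of arbitrarily large degree. An extension of a stable group by a group of order
$p$ is finitely presented, and so it is stable by Corollary \ref{cor:exact}. A
finite normal subgroup of a pro-$p$-group has a filtration by normal subgroups
with steps of order $p$. It therefore suffices to find an infinite stable group.

Let $k$ be a totally imaginary abelian field with $G_k$ infinite. By genus theory
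and \cite{GS}, we can take the compositum of $\QQ(i)$ with a cyclic field of
degree $p$ in which sufficiently many primes ramify. Let $q\neq p$ be a prime,
and let $k_n$ be the layers of the cyclotomic $\ZZ_q$-extension of $k$. By
Washington's theorem \cite{Washington}, the $p$-class groups of the $k_n$ have
bounded order. Each injects into the next, so they are constant from some layer
$k_m$ on.

Let $n\geq m$, let $\Omega$ be the maximal unramified pro-$p$-extension of $k_n$,
and let $\Delta=\Gal(k_n/k_m)$. Then $\Gal(\Omega/k_m)=G_{k_n}\rtimes\Delta$. The
group $\Delta$ has order prime to $p$ and acts trivially on the abelianization of
$G_{k_n}$, so it acts trivially on $G_{k_n}$. Thus $\Omega^\Delta/k_m$ is a
pro-$p$-extension. Its ramification indices are prime to $p$, so it is
unramified, and it contains every unramified pro-$p$-extension of $k_m$. Hence
$G_{k_n}\cong G_{k_m}$, and $G_0=G_{k_m}$ is infinite and stable.
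\end{proof}

\section{Infinite class field towers}\label{sec:towers}
We now combine Section \ref{sec:extension} with the Golod--Shafarevich condition.

\subsection{Prescribing the initial layers}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a virtually Golod--Shafarevich pro-$p$-group and let $n\geq 2$.
There are infinitely many number fields $K$ such that
\[
  G_K/P_n(G_K)\cong \Gamma/P_n(\Gamma)
\]
and $G_K$ is virtually Golod--Shafarevich. In particular, these fields have
infinite $p$-class field towers.
\end{theorem}

\begin{proof}
Write $\Gamma=F/R_\Gamma$ with $F$ free of rank $d=d(\Gamma)$, and put
$S=R_\Gamma P_n(F)$. Choose $\rho_1,\dots,\rho_t\in R_\Gamma$ whose normal closure
$R_1$ satisfies $R_1P_n(F)=S$. Let $\Gamma_1\subseteq\Gamma$ be an open subgroup
with a surjection $\theta\colon\Gamma_1\to V=\langle\cX\mid\cR\rangle$ as in
Lemma \ref{lem:light}. Let $\Gamma_0$ be an open normal subgroup of $\Gamma$
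contained in $\Gamma_1\cap P_n(\Gamma)$. All of these are fixed, and the implied
constants below depend only on them. We let $\eps$ tend to $0$.

\medskip\noindent\emph{A finite quotient.}
Let $N$ be the intersection of $\Gamma_0$ with the conjugates of
$\theta^{-1}(V_\eps)$ in $\Gamma$, of which there are at most $[\Gamma:\Gamma_1]$.
Let $Q=\Gamma/N$ have order $p^\ell$, exponent $p^e$ and class $c$. By Lemma
\ref{lem:light} we have $\ell=O(\eps^{-3/2})$. Also $\ell\to\infty$, since $V$ is
infinite.

By \eqref{eq:filtration}, there is an integer $k=O(\log\eps^{-1})$ with
$D_k(\Gamma_0)\subseteq N$. The group $\Gamma_0/D_k(\Gamma_0)$ has exponent at
most $pk$, so $p^e=O(k)$. Each factor $D_i(\Gamma_0)/D_{i+1}(\Gamma_0)$ is a
module over $\FF_p[\Gamma/\Gamma_0]$, whose augmentation ideal is nilpotent, so
$c=O(k)$. It follows that $e(d+\lceil\log_2c\rceil)=O(\log^2k)$.

Apply Theorem \ref{thm:finite} with $b=5d(\ell+1)+t$. We get a totally imaginary
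field $K_0$ with
\[
  G_{K_0}\cong Q\,,\qquad u(K_0)\geq b\geq2r(Q)+t+d+1\,,\qquad
  [K_0:\QQ]=o(\eps^{-2})\,.
\]

\medskip\noindent\emph{The last step.}
Let $R\subseteq F$ be the preimage of $N$, so that
$R\subseteq S\subseteq\Phi(F)$, and put $R'=R_1\Phi(R)$. Case (a) of Proposition
\ref{prop:step} applies to $K_0$ and $G'=F/R'$. It gives a field $K$ with
$[K:K_0]\leq p^2$ and
\[
  G_K=F/R''\,,\qquad R''[R,R]=R_1\Phi(R)\,.
\]
We have $R''\subseteq S$ and $R_1\subseteq R''\Phi(S)$. Hence
$S=R''P_n(F)\Phi(S)$, and so $S=R''P_n(F)$. This says that
$G_K/P_n(G_K)=\Gamma/P_n(\Gamma)$ as quotients of $F$.

\medskip\noindent\emph{Counting relations.}
By \eqref{eq:shaf}, the group $R''$ is normally generated in $F$ by
$r(G_K)=o(\eps^{-2})$ elements. Let $F_1\subseteq F$ be the preimage of
$\Gamma_1$. Then $R''$ is normally generated in $F_1$ by
$h=[\Gamma:\Gamma_1]\,r(G_K)=o(\eps^{-2})$ elements. Since
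$R''\subseteq R_\Gamma\Phi(R)$, their images in $\Gamma$ lie in $\Phi(N)$. By
\eqref{eq:filtration}, their images in $V$ lie in $V_{\eps^2}$. We can therefore
represent them by a set $\cR'$ of at most $h$ elements of $F(\cX)$, each of weight
at most $\eps^2$.

The open subgroup $F_1/R''$ of $G_K$ maps onto $\langle\cX\mid\cR\cup\cR'\rangle$,
and $W(\cR')\leq h\eps^2\to0$. So for all small $\eps$ we have
\[
  W(\cX)-W(\cR\cup\cR')>1\,,
\]
and $G_K$ is virtually Golod--Shafarevich. As $u(K)\geq b\to\infty$, we obtain
infinitely many fields.
\end{proof}

\subsection{Class groups}

\begin{theorem}\label{thm:class}
A finite abelian $p$-group is the $p$-class group of a number field with
infinite $p$-class field tower if and only if it is neither cyclic nor
isomorphic to $(\ZZ/2\ZZ)^2$. Each such group occurs for infinitely many fields.
\end{theorem}

\begin{proof}
If the abelianization of $G_K$ is cyclic, then $G_K$ is cyclic. If it is
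$(\ZZ/2\ZZ)^2$, then $[G_K,G_K]$ is procyclic \cite{Taussky}. In both cases $G_K$
has an open abelian subgroup, which is finite because it is a $p$-class group.

For any other $A$, take the group $\Gamma$ of Lemma \ref{lem:freeproduct}, and
choose $n$ with $p^{n-2}A=0$. Theorem \ref{thm:main} gives infinitely many fields
with infinite tower whose $p$-class group $A'$ satisfies $A'/p^{n-1}A'\cong A$.
Then $p^{n-2}A'=p^{n-1}A'$, so this group is zero and $A'\cong A$.
\end{proof}

\subsection{The Fontaine--Mazur conjecture in bounded dimension}
We apply Theorem \ref{thm:main} to a group of the kind introduced by Golod
\cite{Golod}, which has a dense torsion subgroup. The point to check is that the
absence of infinite $n$-dimensional representations is visible at finite depth,
uniformly in the coefficient field.

\begin{theorem}\label{thm:fm}
For every $n\geq1$ there are infinitely many number fields $K$ such that $G_K$
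is infinite and every continuous homomorphism $G_K\to\GL_n(\overline{\QQ}_p)$
has finite image.
\end{theorem}

\begin{proof}
Let $F$ be free on $x_1,x_2$, both of weight $2/3$. For each word $w$ in
$x_1^{\pm1},x_2^{\pm1}$, choose $k(w)\geq1$ in such a way that
$\sum_w(2/3)^{p^{k(w)}}<1/3$. The quotient $\Gamma$ of $F$ by the relations
$w^{p^{k(w)}}$ is Golod--Shafarevich.

Let $X_1,X_2$ be the universal matrices over the coordinate ring of
$\GL_n\times\GL_n$ over $\ZZ$. Let $\mathfrak a$ be the ideal generated by $p$ and
the entries of all the matrices $w(X_1,X_2)^{p^{k(w)}}-1$. At any field-valued
zero of $\mathfrak a$, the $X_i$ generate a group of unipotent matrices. By
Kolchin's theorem, every product of $n$ factors $X_i-1$ vanishes there. So there
is an integer $a\geq1$ such that the $a$th power of every entry of every such
product lies in $\mathfrak a$.

Put $j=4na$. Choose words $y_1,\dots,y_h$ generating the open subgroup $P_j(F)$,
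and let $k=\max_ik(y_i)$. Choose $m>na$ with $P_m(F)\subseteq P_{k+2}(P_j(F))$.
Theorem \ref{thm:main} gives infinitely many $K$ for which $G=G_K$ is an infinite
quotient of $F$ with $G/P_m(G)=\Gamma/P_m(\Gamma)$. Thus
\begin{equation}\label{eq:approx}
  w^{p^{k(w)}}\in P_m(G)\qquad\text{for every word }w\,.
\end{equation}

Let $\rho\colon G\to\GL_n(\overline{\QQ}_p)$ be continuous. It is defined over a
finite extension $E$ of $\QQ_p$. Write $\|\cdot\|$ for the largest absolute value
of an entry of a matrix. Let $\alpha_i$ be the largest norm of a product of $i$
factors from $\{\rho(x_1)-1,\rho(x_2)-1\}$. The joint spectral radius
\[
  \alpha=\lim_i\alpha_i^{1/i}=\inf_i\alpha_i^{1/i}
\]
does not depend on the basis. It is less than $1$, because $G$ acts unipotently on
the reduction of a stable lattice.

Let $\varpi\in\overline{\QQ}_p$ satisfy $\alpha<|\varpi|<1$. The matrices
$(\rho(x_i)-1)/\varpi$ generate a bounded semigroup, and so they preserve a
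lattice over $E(\varpi)$. In a basis of this lattice $\rho\equiv1$ modulo
$\varpi$, and by induction
\begin{equation}\label{eq:congruence}
  \rho(P_i(G))\equiv1\pmod{\varpi\,(p,\varpi)^{i-1}}\,.
\end{equation}
By \eqref{eq:approx}, evaluation at $(\rho(x_1),\rho(x_2))$ sends $\mathfrak a$
into the ideal $(p,\varpi^m)$. Therefore
$\alpha^{na}\leq\alpha_n^a\leq\max(|p|,|\varpi|^m)$. Letting $|\varpi|$ tend to
$\alpha$ and using $m>na$, we find that $\alpha^{na}\leq|p|$. We may thus take
$|\varpi|=|p|^{1/(2na)}$. Then \eqref{eq:congruence} shows that $\rho\equiv1$
modulo $p^2$ on $H=P_j(G)$.

Let $\beta=\max_i\|\rho(y_i)-1\|\leq|p|^2$. The binomial theorem gives
$\max_i\|\rho(y_i)^{p^k}-1\|=|p|^k\beta$. On the other hand,
$y_i^{p^k}\in P_m(G)\subseteq P_{k+2}(H)$ by \eqref{eq:approx}, and every
$g\in P_{k+2}(H)$ satisfies $\|\rho(g)-1\|\leq|p|^{k+1}\beta$. Hence $\beta=0$,
and $\rho$ factors through the finite group $G/P_j(G)$.
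\end{proof}

\appendix
\section{Weights on open subgroups}\label{app}
The following statement was used in Lemma \ref{lem:light}. Its proof follows
Ershov's analysis of open subgroups \cite[Section 3]{Ershov} and uses the
contraction of weights from \cite{EJ}.

\begin{proposition}\label{prop:contraction}
Every Golod--Shafarevich group $V$ has an open subgroup with a presentation and
weights such that $W(\cX)-W(\cR)>1$ and $\sum_{x\in\cX}W(x)^{3/2}<1$.
\end{proposition}

We quote two facts. Let $V=\langle\cX\mid\cR\rangle$ with $W(\cX)-W(\cR)>1$.
\begin{itemize}
\item[(E1)] \cite[Corollary 2.2, Proposition 2.3, Lemma 2.4]{Ershov} The weights
  can be chosen to be positive integral powers of one number $t\in(0,1)$. If
  $c_k=\dim V_{t^k}/V_{t^{k+1}}$, then the product
  $\prod_{k\geq1}(1+t^k+\dots+t^{(p-1)k})^{c_k}$ diverges.
\item[(E2)] \cite[Lemmas 3.3--3.5]{Ershov} Let $F'\subset F(\cX)$ have index $p$.
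  After a change of basis which preserves $W$ and the weights of the generators,
  there is an element $x\in\cX$ outside $F'$ such that $F'$ is free on
  \[
    \cX'=\{x^p\}\cup\{[y,\underbrace{x,\dots,x}_{j}]:
    y\in\cX\setminus\{x\},\ 0\leq j<p\}\,.
  \]
  With $\tau=W(x)$, these elements have weights $\tau^p$ and $W(y)\tau^j$, and
  the restriction of $W$ to $F'$ is the function defined by these weights
  on $\cX'$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:contraction}]
In (E2), suppose that $F'$ contains $\cR$. The image of $F'$ in $V$ is
$\langle\cX'\mid\cR'\rangle$, where $\cR'$ consists of the commutators
$[\rho,x,\dots,x]$ with $\rho\in\cR$ and with $x$ repeated $j$ times,
$0\leq j<p$. Putting $f=1+\tau+\dots+\tau^{p-1}$, we get
\begin{equation}\label{eq:schreier}
  W(\cX')-1=f\,(W(\cX)-1)\,,\qquad W(\cR')\leq f\,W(\cR)\,.
\end{equation}

Choose the weights as in (E1), and refine the filtration $(V_{t^k})_k$ to a chain
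of subgroups with steps of index $p$. In a step between $V_{t^k}$ and
$V_{t^{k+1}}$, the element $x$ does not map into $V_{t^{k+1}}$, so $\tau\geq t^k$.
By (E1), we obtain open subgroups $\langle\cX'\mid\cR'\rangle$ for which
\eqref{eq:schreier} holds with $f$ arbitrarily large.

Put $b=W(\cX)-W(\cR)-1>0$, so that $W(\cX')-W(\cR')\geq fb$. Take $f$ so large
that $c=fb/2>1$, and define new weights on $\cX'$ by $W'(x)=W(x)/c$. Then
$W'(\rho)\leq W(\rho)/c$ for every $\rho$, and hence
$W'(\cX')-W'(\cR')\geq2$. As $f\to\infty$, the sum $W'(\cX')$ stays bounded by
\eqref{eq:schreier}, while every $W'(x)$ is less than $1/c$. Therefore
$\sum_xW'(x)^{3/2}\leq c^{-1/2}W'(\cX')$ tends to $0$.
\end{proof}

\end{document}
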